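\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}

\newtheorem{pro}{Proposition}[section]
\newtheorem{thm}[pro]{Theorem}
\newtheorem{lem}[pro]{Lemma}
\newtheorem{cor}[pro]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[pro]{Definition}
\newtheorem{nota}[pro]{Notation}
\newtheorem{note}[pro]{Note}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H^3}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cE}{\mathcal E}
\newcommand{\bG}{\overline G}
\newcommand{\bM}{\overline M}

\begin{document}

\begin{center}
{\bf Conservative Subgroup Separability For Hyperbolic $3$-Manifolds}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

{\bf Abstract.} We prove that a convex cocompact subgroup of a cusped hyperbolic $3$-manifold group can be separated from finitely many other elements in a finite cover with the same number of cusps. The cover can have any sufficiently large odd degree. Finitely many closed geodesics not carried by the subgroup can be required to lift to single curves, and this also holds in closed manifolds. It follows that every one-cusped hyperbolic $3$-manifold has a cofinal tower of one-cusped covers whose systoles tend to infinity.

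\section{Introduction}

Throughout, a {\it hyperbolic $3$-manifold} $M$ is connected, orientable, complete and of finite volume. A {\it prime geodesic} is a closed geodesic $\gamma:S^1\to M$ which is not a multiple of a shorter one. Two prime geodesics are {\it distinct} if their images differ. Covers are allowed to be disconnected. An {\it elevation} of $\gamma$ to a cover $Y\to M$ is a component of the pulled-back cover of $S^1$, together with its map to $Y$. Thus the elevations correspond to the cycles of the monodromy permutation of $\gamma$. We call $\gamma$ {\it inert} in $Y$ if it has exactly one elevation. Following \cite{BC2}, we call $Y$ {\it conservative} if each cusp of $M$ has connected preimage.

The separability theorems of Agol \cite{A} and Wise \cite{W} provide many finite covers of $M$, and Wise's omnipotence theorem controls the degrees of the elevations of given geodesics in regular covers. These results give no useful bound on the number of cusps or elevations. Regular covers cannot do so in general, since the deck group is abelian as soon as one cusp has connected preimage or one geodesic is inert.

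In dimension two such control is available. Masters and Zhang \cite{MZ1} proved that, for a compact surface with boundary, a finitely generated subgroup without peripheral elements can be separated from finitely many other elements in a cover with the same number of boundary components. In \cite{MZ2} they obtained covers of this kind in all large degrees of an arithmetic progression. Baker and Cooper \cite{BC2} gave another proof and a refinement of the first result, and named the property {\it conservative subgroup separability}.

The problem treated here is whether this property holds in dimension three. For a fibered knot complement one gets many one-cusped covers by applying the surface theorem to the fiber. Garoufalidis and Reid \cite{GR} constructed irregular one-cusped covers of certain knot complements from special permutation groups. In the other direction, Petersen \cite{P} showed that the Bianchi groups have only finitely many maximal one-cusped congruence subgroups. We have not found a result for general $M$ in the literature, even when the subgroup to be separated is trivial. We prove the following.

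\begin{thm}\label{main}
Let $M$ be a hyperbolic $3$-manifold and let $\gamma_1,\dots,\gamma_m$ be distinct prime geodesics in $M$, with $m\geq1$ if $M$ is closed. Let $H<\pi_1(M)$ be a convex cocompact subgroup which contains no conjugate of a nontrivial power of any $\gamma_i$, and let $B\subset\pi_1(M)\setminus H$ be finite. Then for every sufficiently large odd $n$ there is a connected, based, $n$-fold cover $Y\to M$ such that
\newline (1) $Y$ is conservative;
\newline (2) each $\gamma_i$ is inert in $Y$;
\newline (3) $\pi_1(Y)$ contains $H$ and is disjoint from $B$.
\newline The same holds for every sufficiently large even $n$ if some homomorphism $\pi_1(M)\to\Z/2$ is nonzero on each $\gamma_i$ and on each cusp subgroup.
\end{thm}

For closed $M$ the condition on even degrees is also necessary, as one sees by taking the sign of the monodromy.

\begin{cor}\label{tower}
Every hyperbolic $3$-manifold $M$ has a tower of finite connected covers $M=M_1\leftarrow M_2\leftarrow\cdots$ such that $\bigcap_j\pi_1(M_j)=1$, each $M_j$ has as many cusps as $M$, the length of the shortest closed geodesic of $M_j$ tends to infinity, and for each prime geodesic of $M$ the number of its elevations to $M_j$ is eventually constant.
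\end{cor}

Here is the plan of the proof. Dehn filling reduces the theorem to the closed case. If a cover contains two disjoint lifts of the same immersed closed surface, we may cut along both and reglue crosswise. This {\it switch} is the analogue of the cross-join of \cite{BC2}, and of Higman's way of joining coset diagrams to reach all large degrees (see \cite{E}). A switch can merge two elevations. However, the surface meets many other elevations, and the switch may break these apart.

We deal with this in two steps. In Sections \ref{surf} and \ref{quot} we find quasi-Fuchsian surfaces which cross the $\gamma_i$, and a virtually special quotient of $\pi_1(M)$ in which the surface groups are finite while the $\gamma_i$ stay independent. In Section \ref{switch} we use cyclic covers coming from this quotient, in which the crossing points of one surface can be positioned independently of each other. There the unwanted effects of one switch can be cancelled by a second. Section \ref{aux} supplies the covers which take care of $H$, $B$ and the residue of the degree, and Section \ref{final} combines the pieces.

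\section{Quasi-Fuchsian surfaces crossing the geodesics}\label{surf}

Until the last part of Section \ref{final}, the manifold $M=G\backslash\HH$ is closed and $m\ge1$. Let $g_i\in G$ represent $\gamma_i$, let $\ell_i$ be its oriented axis, and let $\cL$ be the set of all $G$-translates of $\ell_1,\dots,\ell_m$.

We first list the results from group theory that we use. ``Virtually special'' means virtually compact special. A finite family $\cP$ of subgroups of a group $\Gamma$ is {\it almost malnormal} if, for $P,P'\in\cP$, the group $P\cap xP'x^{-1}$ is finite unless $P=P'$ and $x\in P$. The family $\{\langle g_i\rangle\}$ in $G$ is an example. A {\it filling} of $(\Gamma,\cP)$ is the quotient of $\Gamma$ by the normal closure of subgroups $N_P\lhd P$, $P\in\cP$. A statement holds for {\it all deep fillings} if there are finite index subgroups $\dot P<P$ such that it holds whenever each $N_P$ is a finite index subgroup of $\dot P$.

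The group $G$ is hyperbolic and virtually special \cite{A}. Let $\Gamma$ be any hyperbolic, virtually special group.

\medskip\noindent (F1) Every quasiconvex subgroup of $\Gamma$ is separable, and has a finite index subgroup which is a retract of a finite index subgroup of $\Gamma$ \cite{HW1}. If $L_1,\dots,L_s$ are quasiconvex subgroups and $x_0,\dots,x_s\in\Gamma$, then $x_0L_1x_1\cdots L_sx_s$ is closed in the profinite topology \cite{Mi}.

\medskip\noindent (F2) If $\cP$ is an almost malnormal family of quasiconvex subgroups, then all deep fillings of $(\Gamma,\cP)$ are hyperbolic and virtually special. This is the malnormal special quotient theorem \cite{W,AGM}.

\medskip\noindent (F3) If $\cP\sqcup\cP'$ is an almost malnormal family of quasiconvex subgroups, then in all deep fillings of $(\Gamma,\cP)$ the members of $\cP'$ embed and form an almost malnormal family. Indeed $\Gamma$ is hyperbolic relative to $\cP\sqcup\cP'$ \cite{Bow}, and we apply \cite[Theorem 1.1]{O} with trivial kernels on $\cP'$.

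\medskip\noindent (F4) A quasiconvex subgroup $L<\Gamma$ has finite height \cite{GMRS}, and the height is zero exactly when $L$ is finite. If $L$ is infinite, there is an almost malnormal family $\cP$ of quasiconvex subgroups, each having a finite index subgroup conjugate into $L$, such that in all deep fillings of $(\Gamma,\cP)$ the image of $L$ is quasiconvex and of smaller height. This is the height reduction theorem of Agol, Groves and Manning \cite[Appendix]{A}.

\begin{lem}\label{homology}
Let $\Gamma$ be hyperbolic and virtually special. Let $u_1,\dots,u_k\in\Gamma$ generate infinite cyclic groups with pairwise trivial intersections. There is a finite index subgroup $\Gamma_1<\Gamma$ such that, for each finite index subgroup $\Gamma_2<\Gamma_1$, the least positive powers of $u_1,\dots,u_k$ lying in $\Gamma_2$ are linearly independent in $H_1(\Gamma_2;\Q)$.
\end{lem}

\begin{proof}
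Suitable powers of the $u_j$ freely generate a quasiconvex subgroup $U$. By (F1), a finite index subgroup $\Gamma_1$ retracts onto a finite index subgroup of $U$. The composite $\Gamma_1\to U\to\Z^k$ detects the independence.
\end{proof}

\begin{defi}
A subgroup of $G$ is {\it admissible} if it is convex cocompact and contains no conjugate of a nontrivial power of any $g_i$.
\end{defi}

\begin{lem}\label{projection}
Let $L$ be admissible and let $Z\subset\HH$ be a closed $L$-invariant set with compact quotient. Then the orthogonal projections of the sets $xZ$, $x\in G$, to the lines of $\cL$ have uniformly bounded diameter.
\end{lem}

\begin{proof}
We may enlarge $Z$ to be convex, and we may take $x=1$. If the projection of $Z$ to $\ell\in\cL$ is long, then a long segment of $\ell$ lies in the $1$-neighborhood of $Z$. This neighborhood meets any $G$-orbit in a bounded number of $L$-orbits. Let $g$ generate the stabilizer of $\ell$. If the segment is long enough, it contains two points $g^ap\ne g^bp$ in the same $L$-orbit. As $G$ acts freely, $g^{a-b}\in L$, which is impossible.
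\end{proof}

\begin{pro}\label{surface}
There are a finite regular cover $M'\to M$ and a closed, embedded, oriented surface $S\subset M'$ such that
\newline (1) each component of $S$ is incompressible and has admissible fundamental group;
\newline (2) each elevation of each $\gamma_i$ to $M'$ has nonzero algebraic intersection number with $S$.
\end{pro}

\begin{proof}
Take a deep filling of $(G,\{\langle g_i\rangle\})$. By (F2) it is hyperbolic and virtually special. By (F3), with $\cP'$ given by one further prime geodesic, it has an element of infinite order. So by Lemma \ref{homology} it has a finite index subgroup mapping onto $\Z$. Since the $g_i$ have finite order in the filling, we get a nonzero class $\psi$ in the first cohomology of a finite cover of $M$ which vanishes on all elevations of all the $\gamma_i$.

Apply Lemma \ref{homology} in $G$ to each $g_i$, and pass to a common regular cover $M'$. The deck group is transitive on the elevations of each $\gamma_i$, so all elevations are nonzero in $H_1(M';\Q)$. Choose $\phi\in H^1(M';\Q)$ nonzero on all of them. Every class on the line $\phi+\R\psi$ has the same property.

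By \cite{T2}, the fibered classes are the rational points in the open cones over certain top-dimensional faces of the Thurston norm ball, which is a compact rational polytope. Such a cone contains no line, and its boundary contains no fibered class. Hence some rational class on our line is not fibered. Let $\chi$ be a nonzero integral multiple of it. Let $S$ be an incompressible surface dual to $\chi$ with no separating component.

By the theorem of Thurston and Bonahon \cite{T1,Bon}, each component of $S$ is quasi-Fuchsian or a fiber. If one were a fiber, the others would be parallel to it and $\chi$ would be fibered. So all components are quasi-Fuchsian. Finally, $\chi$ vanishes on loops in $S$, and is nonzero on every conjugate of a nontrivial power of $g_i$ lying in $\pi_1(M')$. This proves (1) and (2).
\end{proof}

\begin{nota}\label{planes}
Put $G'=\pi_1(M')$, and make $S$ transverse to all elevations of the $\gamma_i$. A {\it sheet} is a component of the preimage of $S$ in $\HH$. The sheets are disjoint and each separates $\HH$. By Lemma \ref{projection}, a sheet meets a line of $\cL$ in finitely many points, so their algebraic intersection number is $0$ or $\pm1$. By Proposition \ref{surface}(2), for each $i$ we can fix a sheet $\Pi_i$ which $\ell_i$ crosses an odd number of times.
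\end{nota}

\section{Construction of the quotient $\bG$}\label{quot}

\begin{lem}\label{combine}
Given finitely many admissible subgroups, there is an admissible subgroup containing a conjugate of each.
\end{lem}

\begin{proof}
It suffices to treat two subgroups $L_1,L_2$. They have infinite index, so their limit sets are nowhere dense. The axes of elements of $G$ are dense in the space of geodesics, while $\cL$ is locally finite. So some $h\in G$ has an axis $\alpha\notin\cL$ with neither endpoint in these limit sets.

Choose small half-spaces $U_1$ and $U_2$ around the attracting and repelling ends of $\alpha$, bounded by planes orthogonal to $\alpha$, such that the closure of $U_j$ is disjoint from its translates by $L_j\setminus\{1\}$. For large $t$, Klein's combination theorem \cite{Ma} shows that $L=\langle L_1,h^tL_2h^{-t}\rangle$ is convex cocompact and is the free product of these two subgroups. The $L$-translates of the slab $U_1\cap h^tU_2$ are disjoint, and their dual tree is the Bass--Serre tree.

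An element of $L$ not conjugate into a factor therefore has a conjugate whose axis crosses the slab. The projection of that axis to $\alpha$ has length tending to infinity with $t$, so the two lines stay close for a long time. By Lemma \ref{projection} for the admissible group $\langle h\rangle$, the axis is not in $\cL$ once $t$ is large. Thus $L$ is admissible.
\end{proof}

Fix an admissible subgroup $L$ containing conjugates of $H$ and of the stabilizers in $G'$ of $\Pi_1,\dots,\Pi_m$. The next lemma is a simple relative of the trivial wall projections of Haglund and Wise \cite{HW2}.

\begin{lem}\label{dihedral}
There is a normal subgroup $R_0\lhd G$, contained in $G'$, such that
\newline (1) $L$ has finite image in $G/R_0$;
\newline (2) each $g_i$ has infinite order in $G/R_0$;
\newline (3) each sheet in $R_0\Pi_i$ which meets $\ell_i$ is of the form $g_i^a\Pi_i$.
\end{lem}

\begin{proof}
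It suffices to do this for one $i$ at a time and intersect the resulting subgroups. Let $Z\neq\emptyset$ be a closed convex $L$-invariant set with compact quotient. Let $d$ bound the diameters of the projections to $\ell_i$ of all sheets and all translates of $Z$. Let $g\in G'$ be a positive power of $g_i$ with translation length greater than $3d$, and put $A_j=g^j\Pi_i$. Then the sets $A_j\cap\ell_i$ lie in disjoint intervals, and no translate of $Z$ meets two different $A_j$.

Let $C_j$ be the stabilizer of $A_j$ in $G'$. By cocompactness, the set of $x\in G$ with $xZ\cap A_j\neq\emptyset$ has the form $C_jF_jL$ with $F_j$ finite. Hence
$$E_1=\{y\in G:\mbox{some translate of $Z$ meets both $A_0$ and $yA_1$}\}=C_0F_0LF_1^{-1}C_1 .$$
The sheets meeting $\ell_i$ form finitely many $\langle g^2\rangle$-orbits; choose a representative of each. Let $E_2$ be the set of $y\in G'$ such that, for $j=0$ or $j=1$, the sheet $yA_j$ is the representative of an orbit other than $\langle g^2\rangle A_j$. This is a finite union of cosets of $C_0$ and $C_1$.

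The set $E=E_1\cup E_2$ is disjoint from $\langle g^2\rangle$. By (F1) there is a finite index normal subgroup $G_1\lhd G$, contained in $G'$, which misses $\langle g^2\rangle E$. Then $G_2=\langle g^2\rangle G_1$ misses $E$. It follows that

\smallskip\noindent (a) no translate of $Z$ meets both a sheet of $G_2A_0$ and a sheet of $G_2A_1$;

\noindent (b) for $j=0,1$, the sheets of $G_2A_j$ meeting $\ell_i$ are those of $\langle g^2\rangle A_j$.

\smallskip
By (b), $A_0$ and $A_1$ project to disjoint surfaces in $G_2\backslash\HH$. Recording the successive crossings of a loop with these surfaces defines a homomorphism
$$f:G_2\to\langle a_0,a_1\mid a_0^2,\ a_1^2\rangle .$$
Again by (b), $f(g^2)$ is conjugate to $a_0a_1$, which has infinite order. By (a), $f(G_2\cap xLx^{-1})$ has order at most two for every $x\in G$. The group $\ker f$ has finitely many conjugates in $G$, and their intersection satisfies (1)--(3).
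\end{proof}

By (F1), choose a finite index normal subgroup $G_0\lhd G$ with $HG_0\cap B=\emptyset$. If a homomorphism $G\to\Z/2$ as in Theorem \ref{main} exists, fix one and take $G_0$ inside its kernel.

\begin{pro}\label{quotient}
There is a normal subgroup $R\lhd G$, contained in $R_0\cap G_0$, such that
\newline (1) $\bG=G/R$ is hyperbolic and virtually special;
\newline (2) the images $\bar g_i$ have infinite order and $\{\langle\bar g_i\rangle\}$ is almost malnormal;
\newline (3) $L$ has finite image in $\bG$.
\end{pro}

\begin{proof}
Consider the quotients $\Gamma$ of $G$ with kernel in $R_0\cap G_0$ which satisfy (1) and (2), and in which the image of $L$ is quasiconvex. The group $G$ is one of them. Choose $\Gamma$ so that the image of $L$ has least height, and suppose that this image is infinite. Let $\cP$ be given by (F4).

By Lemma \ref{dihedral}, each $P\in\cP$ has finite image in $G/(R_0\cap G_0)$, whereas each $g_i$ has infinite order there. So $P$ meets every conjugate of $\langle g_i\rangle$ in $\Gamma$ trivially, and $\cP\sqcup\{\langle g_i\rangle\}$ is almost malnormal. For the same reason we can choose a deep filling of $(\Gamma,\cP)$ whose kernels $N_P$ die in $G/(R_0\cap G_0)$. By (F2), (F3) and (F4), this filling is a quotient of the kind considered, with smaller height. This contradiction proves (3).
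\end{proof}

Let $\bM=R\backslash\HH$, a regular cover of $M$ with deck group $\bG$. The elevations of the $\gamma_i$ to $\bM$ are parametrized by $\R$, and we call them {\it lines}. By Proposition \ref{quotient}(2), the stabilizers in $\bG$ of two different lines intersect trivially.

Let $\lambda_i$ and $\Sigma_i$ be the images in $\bM$ of $\ell_i$ and $\Pi_i$. The surface $\Sigma_i$ is embedded and two-sided because $R\subset G'$, and it is closed by Proposition \ref{quotient}(3).

\begin{note}\label{odd}
The line $\lambda_i$ crosses $\Sigma_i$ an odd number of times. To see this, suppose that $r\in R$ and that $r\Pi_i$ meets $\ell_i$. By Lemma \ref{dihedral}(3), $r^{-1}g_i^a$ stabilizes $\Pi_i$ for some $a$. The stabilizer of $\Pi_i$ in $G$ has finite image in $\bG$, so $a=0$ and $r\Pi_i=\Pi_i$.
\end{note}

\begin{nota}\label{D}
Only finitely many lines meet $\Sigma_1\cup\dots\cup\Sigma_m$, each finitely many times. List them as $\lambda_1,\dots,\lambda_k$, the first $m$ being those above. On each $\lambda_j$ choose a compact arc containing all these crossings in its interior, and call it the {\it $j$-th strand}. Let $D\subset\bM$ be a compact connected submanifold whose interior contains all the $\Sigma_i$ and all the strands. Define the finite set
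$$F=\{s\in\bG\setminus\{1\}: sD\cap D\neq\emptyset\}.$$
A {\it copy} of $D$ in a cover $Y\to M$ is an embedding $D\to Y$ commuting with the maps to $M$. A copy is determined by the image of one point. So there is a number $\Delta$, independent of $Y$, such that each copy meets at most $\Delta$ copies, itself included.
\end{nota}

\section{Merging elevations}\label{switch}

Suppose that a finite cover $Y\to M$ contains two disjoint copies of $D$. Cut $Y$ along the two copies of $\Sigma_i$, and glue the positive side of each to the negative side of the other. The result is a cover of $M$ of the same degree. We call this operation an {\it $i$-switch}.

Say that $j$ is {\it $i$-active} if $\lambda_j$ crosses $\Sigma_i$ an odd number of times. After an $i$-switch, an elevation entering the $j$-th strand of one copy passes to the other copy at each crossing. So it leaves by the $j$-th strand of the other copy if $j$ is $i$-active, and by that of the same copy if not. By Note \ref{odd}, $i$ is $i$-active.

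We now build covers in which the strands of a copy can be placed almost anywhere. By residual finiteness and Lemma \ref{homology}, there is a finite index normal subgroup $K\lhd\bG$ which misses $F$ and for which the generators of the stabilizers in $K$ of $\lambda_1,\dots,\lambda_k$ are independent in $H_1(K;\Q)$. Put
$$X=K\backslash\bM,\qquad Q=\bG/K .$$
Each elevation $c$ of a $\gamma_i$ to $X$ has a class in $H_1(K;\Z)$. Let $c_j$ be the elevation covered by $\lambda_j$. For every $y\in Q$, the translate $yD$ is a copy of $D$ in $X$ with strands on $yc_1,\dots,yc_k$. These $k$ elevations have independent classes, and in particular they are distinct. Every elevation of $\gamma_i$ to $X$ has the form $yc_i$.

Suppose that $z:K\to\Z$ is nonzero on all these elevations, and let $V=\prod_c z(c)$ be the product of its values on them. For $q$ prime to $V$, let $X_q\to X$ be the cyclic cover given by $z$ mod $q$. Each $c$ has a single elevation $\tilde c$ to $X_q$, which we rescale to have length one. Each $yD$ lifts to $q$ copies of $D$ in $X_q$. We call these the copies of {\it kind} $y$.

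\begin{lem}\label{place}
Given $\epsilon>0$ and an integer $b$, we can choose $z$ so that the following holds for all sufficiently large $q$ prime to $V$. For any $y\in Q$, any points $p_j\in\widetilde{yc_j}$, $j=1,\dots,k$, and any $b$ copies of $D$ in $X_q$, there is a copy of kind $y$, disjoint from those $b$ copies, whose $j$-th strand lies within $\epsilon$ of $p_j$ for every $j$.
\end{lem}

\begin{proof}
There is a finite set of nonzero characters $a\in\Z^k$ such that any closed subgroup of $(\R/\Z)^k$ killed by none of them is $\epsilon/3$-dense. Otherwise we would find subgroups $T_1,T_2,\dots$, not $\epsilon/3$-dense, with each nonzero character killing only finitely many of them. A subsequence would converge to a proper closed subgroup. A nonzero character killing the limit would have arbitrarily small, hence trivial, image on the late terms, a contradiction.

For each such $a$ and each $y\in Q$, the rational function
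$$z\mapsto\sum_{j=1}^k\frac{a_j}{z(yc_j)}$$
on ${\rm Hom}(K,\Q)$ is not identically zero, since its denominators are independent linear forms. Choose an integral $z$ at which all these functions are defined and nonzero. Then for each $y$ the closed subgroup
$$\bigl\{\bigl(\theta V/z(yc_1),\dots,\theta V/z(yc_k)\bigr):\theta\in\R/\Z\bigr\}$$
is $\epsilon/3$-dense.

The deck transformation $z(c)\in\Z/q$ rotates $\tilde c$ by $1/q$. So for an integer $u$, the deck transformation $uV$ rotates $\tilde c$ by $(u/q)\,V/z(c)$. Start with any copy of kind $y$; its strands have length less than $1/q$. By density, there is an interval of $\R/\Z$, of positive length independent of $q$ and the $p_j$, such that the translate of this copy by $uV$ has its strands in the required places whenever $u/q$ lies in the interval and $q$ is large. Since $V$ is a unit mod $q$, the number of these translates tends to infinity with $q$. At most $b\Delta$ of them meet the given copies.
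\end{proof}

\begin{pro}\label{merge}
Let $W\to M$ be a finite cover and let $\Theta\subset W$ be compact. Suppose that
\newline (i) to each elevation $e$ of each $\gamma_i$ is assigned a copy of $D$ in $W$ whose $i$-th strand lies on $e$, and these copies are disjoint from each other and from $\Theta$;
\newline (ii) each $\gamma_i$ has an odd number of elevations to $W$.
\newline Then for every sufficiently large even $s$ there is a cover $Y\to M$ of degree $\deg W+s|Q|$ in which every $\gamma_i$ is inert, and into which a neighborhood of $\Theta$ embeds, compatibly with the maps to $M$.
\end{pro}

\begin{proof}
We shall perform switches on $W\sqcup X_{q_1}\sqcup X_{q_2}$. The switches are planned on a one-dimensional model before $z$, $q_1$ and $q_2$ are chosen.

The model consists of the elevations of the $\gamma_i$ to $W$, together with two {\it blocks}. Each block has one oriented circle of length one for each elevation $c$ to $X$. A {\it planned copy} of kind $y$ in a block is a $k$-tuple $A=(A_1,\dots,A_k)$, where $A_j$ is a point, not used before, on the circle $yc_j$ of that block. We also regard the strands of the copies in (i) as points. A {\it planned $i$-switch} of $A$ and $E$ reconnects the model at $A_j$ and $E_j$ for every $i$-active $j$, so that a curve arriving at either point leaves from the other. At every stage the model is a union of oriented closed curves. Those lying over $\gamma_i$ are said to have {\it type} $i$.

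\medskip\noindent{\bf Step 1: attaching $W$.} For each elevation $e$ of $\gamma_i$ to $W$, plan an $i$-switch of its assigned copy with a planned copy in a block. Each $e$ is cut at least once, and every cut in $W$ leads into a block. So now every curve contains an arc in a block. By adding switches inside the blocks, arrange that for each $i$ the number of $i$-switches is even.

Each single reconnection changes the number of curves of its type by one, and the two blocks have equally many circles of each type. Thus by (ii) the number of curves of each type is odd.

\medskip\noindent{\bf Step 2: bringing the curves to one circle.} Suppose that $A_j'$ lies just after $A_j$, and $E_j'$ just after $E_j$, with no other marked points in between. The two reconnections $(A_j,E_j)$ and $(A_j',E_j')$ then exchange the short arcs $[A_j,A_j']$ and $[E_j,E_j']$, and leave the curves otherwise unchanged. Call such a pair of reconnections {\it neutral}.

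A curve of type $i$ contains an arc on some circle $yc_i$ of a block. Plan a copy $A$ of kind $y$ in that block with $A_i$ on this arc, and a copy $E$ of kind $1$ in the first block. Plan copies $A'$ and $E'$ whose points lie just after those of $A$ and $E$, and plan $i$-switches of $(A,E)$ and of $(A',E')$. All the reconnections come in neutral pairs. So the numbers of curves do not change, and each curve keeps part of every arc that it had. The given curve acquires an arc on the circle $c_i$ of the first block. Repeating this, we arrange that for each $i$ every curve of type $i$ has an arc on that circle.

\medskip\noindent{\bf Step 3: merging three curves.} Suppose that there are three different curves of type $i$. Plan four copies $A,E,A',E'$ of kind $1$ in the first block. Put $A_i$ on the first curve, $E_i$ and $A_i'$ on the second, and $E_i'$ on the third. For $j\ne i$ the circle $c_j$ is different from $c_i$; there put $A_j'$ just after $A_j$, and $E_j'$ just after $E_j$. Plan $i$-switches of $(A,E)$ and of $(A',E')$.

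The reconnections with $j\neq i$ come in neutral pairs. The two with $j=i$ merge the three curves into one. So the number of curves of type $i$ drops by two, the other numbers are unchanged, and the conclusion of Step 2 persists. Since all the numbers are odd, after finitely many repetitions there is exactly one curve of each type.

\medskip\noindent{\bf Step 4: carrying out the plan.} Let $b$ be the number of planned copies, and let $\epsilon$ be less than half the least distance between marked points on a block circle. Choose $z$ by Lemma \ref{place}. Let $s$ be large and even. For each prime $p$ dividing $V$ there is a residue mod $p$ different from $0$ and from $s$. So by the Chinese remainder theorem $s=q_1+q_2$ with $q_1,q_2$ both large and prime to $V$.

Identify the two blocks with the elevations in $X_{q_1}$ and $X_{q_2}$. By Lemma \ref{place}, we can realize the planned copies one after another by disjoint copies of $D$. Their strands occur on each circle in the planned cyclic order. Performing the switches therefore gives a cover $Y$ with one elevation of each $\gamma_i$. Its degree is $\deg W+s|Q|$, and nothing has changed near $\Theta$.
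\end{proof}

\section{Covers containing enough copies of $D$}\label{aux}

Fix smooth based loops in $M$ representing a finite generating set of $H$ and the elements of $B$. In a based cover, let $\Theta$ denote the union of the lifts of these loops at the base point. The number of copies of $D$ meeting $\Theta$ is at most a constant $\Delta'$ independent of the cover.

\begin{lem}\label{copies}
There is a finite set $\cE\subset\bG$ of elements of infinite order with the following property. If the monodromy of a finite based cover $W\to M$ factors through $\bG$, and no element of $\cE$ fixes a point of the fiber, then $(W,\Theta)$ satisfies condition (i) of Proposition \ref{merge}.
\end{lem}

\begin{proof}
Put $T=2m\Delta+\Delta'+|F|$. If $s\in F$ has finite order, then $s\notin\langle\bar g_i\rangle$, so $\langle s\bar g_is^{-1}\rangle\cap\langle\bar g_i\rangle=1$. Choose $r\geq1$ such that $s\bar g_i^rs^{-1}$ and $\bar g_i^r$ freely generate a free group, for all such $s$ and all $i$. Let $\cE$ consist of the elements of $F$ of infinite order, together with the elements
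$$\bar g_i^{\,rt}\quad\mbox{and}\quad s\,\bar g_i^{\,rt}s^{-1}\bar g_i^{\,-rt}$$
for $1\le i\le m$, $1\leq t\leq T$ and $s\in F$ of finite order. All of these have infinite order.

Let $e$ be an elevation of $\gamma_i$ to $W$. It is the image of a line $x\lambda_i$ in a component $J\backslash\bM$ of $W$, where $J<\bG$ contains no conjugate of an element of $\cE$. For $1\le t\le T$ put $x_t=x\bar g_i^{\,rt}$ and $J_t=x_t^{-1}Jx_t$. Translating by $x_t$ and projecting gives a map $D\to W$ which sends the $i$-th strand into $e$. These $T$ maps are different, since $J_t$ contains no $\bar g_i^{\,ra}$ with $1\leq a\leq T$. The $t$-th map is an embedding unless $J_t$ meets $F$.

Suppose that some $s\in F$ lies in both $J_t$ and $J_{t+a}$, where $a\geq1$. Then $s$ has finite order, and $J_t$ contains both $s$ and $\bar g_i^{\,ra}s^{-1}\bar g_i^{\,-ra}$. Their product is in $\cE$, a contradiction. So at most $|F|$ of the maps fail to be embeddings. Thus at least $2m\Delta$ copies of $D$ miss $\Theta$ and have their $i$-th strand on $e$.

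Form a graph whose vertices are the pairs consisting of an elevation and such a copy. Join two vertices when their copies intersect. A copy occurs in at most $m$ pairs, so all valences are at most $m\Delta$. Haxell's theorem \cite{H} states that if the vertices of a finite graph with valences at most $\delta$ are partitioned into classes of size at least $2\delta$, then some independent set meets every class. Applied to the partition by elevations, it gives (i).
\end{proof}

Let $\overline H$ be the image of $H$ in $\bG$. It is finite by Proposition \ref{quotient}(3).

\begin{lem}\label{pieces}
There are finite covers $W_H$ and $W_p$ of $M$, one $W_p$ for each prime $p$ dividing $2|Q|$, such that
\newline (1) their monodromies factor through $\bG$, and the elements of $\cE$ act without fixed points;
\newline (2) $W_H$ is connected and based, and $\pi_1(W_H)$ contains $H$ and misses $B$;
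\newline (3) $\deg W_p$ is prime to $p$, and $G$ acts on the fiber of $W_p$ by even permutations.
\end{lem}

\begin{proof}
By Lemma \ref{homology} there is a finite index normal subgroup $K'\lhd\bG$, contained in $G_0/R$, such that each element of $\cE$ has a power in $K'$ which is nonzero in $H_1(K';\Q)$. Choose a prime $\rho$ not dividing $2|Q||\overline H|$ such that these powers are nonzero in $H_1(K';\Z/\rho)$. In the finite group
$$Q'=\bG/[K',K'](K')^\rho$$
every element of $\cE$ has order divisible by $\rho$. So it acts without fixed points on the cosets of any subgroup of order prime to $\rho$.

Let $W_H$ be given by the cosets of the image of $H$ in $Q'$. Its fundamental group lies between $H$ and $HG_0$, which proves (2). Let $\Omega_p$ be the set of cosets of a Sylow $p$-subgroup of $Q'$, and let $W_p$ be given by the diagonal action on $\Omega_p\times\Omega_p$. A permutation $\sigma\times\sigma$ of this set has sign ${\rm sgn}(\sigma)^{2|\Omega_p|}=1$. This proves (3), and (1) holds in both cases.
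\end{proof}

\section{Putting the pieces together}\label{final}

\begin{proof}[Proof of Theorem \ref{main} for closed $M$]
It is enough to consider $n$ in one residue class mod $2|Q|$. By Lemma \ref{pieces}(3), the numbers $\deg W_p$ generate $\Z/2|Q|$.

If $n$ is odd, let $W$ be the disjoint union of two copies of $W_H$ and suitably many copies of the covers $W_p$, chosen so that
\begin{equation}\label{residue}
\deg W\equiv n \pmod{2|Q|}.
\end{equation}
Each $g_i$ acts on the fiber of $W$ as an even permutation of an odd number of points, so it has an odd number of cycles.

If $n$ is even, include also one copy of the fiber product of $W_2$ with the double cover given by the homomorphism $G\to\Z/2$, and again arrange (\ref{residue}). This extra cover satisfies Lemma \ref{pieces}(1), by the choice of $G_0$. Each $g_i$ acts on its fiber by an odd permutation, since $\deg W_2$ is odd. Thus $g_i$ acts on the fiber of $W$ as an odd permutation of an even number of points, and again it has an odd number of cycles.

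In both cases $W$ depends only on the residue class of $n$. Base it in one copy of $W_H$. By Lemma \ref{copies}, the pair $(W,\Theta)$ satisfies both hypotheses of Proposition \ref{merge}. By (\ref{residue}), $n=\deg W+s|Q|$ with $s$ even. So for large $n$ we obtain an $n$-fold cover $Y$ in which every $\gamma_i$ is inert. It is connected because $\gamma_1$ is inert. As $\Theta$ embeds in $Y$, the generators of $H$ lift to loops and the elements of $B$ lift to non-closed paths.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} for cusped $M$]
By Thurston's Dehn filling theorem \cite{T1}, filling the cusps along slopes whose lengths tend to infinity gives closed hyperbolic manifolds $N_t$. The cores of the filling solid tori are distinct prime geodesics. Their complement can be identified with $M$ so that the metrics converge smoothly, on compact sets, to the metric of $M$. For the statement about even $n$, choose the slopes in the kernel of the given homomorphism to $\Z/2$. The homomorphism then descends to $\pi_1(N_t)$ and is nonzero on each core.

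Let $Z\subset H\backslash\HH$ be a compact convex submanifold with smooth, strictly convex boundary and $\pi_1(Z)=H$. Take it large enough to contain the based lifts of loops representing the elements of $B$. These lifts are not closed. For large $t$ the metric of $N_t$, pulled back by $Z\to M\subset N_t$, still has convex boundary. Hence $H$ maps isomorphically onto a subgroup $H_t<\pi_1(N_t)$, and $Z$ embeds as a convex subset of $H_t\backslash\HH$ (see \cite{BC1}). It follows that $H_t$ is convex cocompact, that it misses the image of $B$, and that $Z$ contains every closed geodesic of $H_t\backslash\HH$. The image of $Z$ is disjoint from the cores, so no nontrivial power of a core is conjugate into $H_t$.

The closed geodesics $\gamma_i^t\subset N_t$ homotopic to the $\gamma_i$ converge smoothly to the $\gamma_i$. For large $t$ they are therefore prime, distinct, and different from the cores. Let $Z'$ be a compact neighborhood of $Z$ in $H\backslash\HH$. Since $\gamma_i$ has no closed elevation to $H\backslash\HH$, and $Z'$ meets a fiber of the covering in a finite set, there is a bound on the length of a path along $\gamma_i$ which lifts to $Z'$. So for large $t$ no power of $\gamma_i^t$ lifts to a loop in $Z$, and hence no nontrivial power of $\gamma_i^t$ is conjugate into $H_t$.

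Fix such a $t$. Apply the closed case to $N_t$, the cores and the $\gamma_i^t$, the subgroup $H_t$, and the image of $B$. Restrict the resulting cover to $M$. Each cusp subgroup maps onto the cyclic group generated by the corresponding core, so it acts transitively on the fiber. Thus the restricted cover is conservative, and it satisfies (2) and (3).
\end{proof}

\begin{proof}[Proof of Corollary \ref{tower}]
Enumerate the nontrivial elements of $\pi_1(M)$, and let $\sigma$ be the length of the shortest closed geodesic of $M$. Given $M_j$, apply Theorem \ref{main} to it with $H$ trivial. Let $B$ consist of those of the first $j$ elements which lie in $\pi_1(M_j)$. For the $\gamma_i$ take all elevations to $M_j$ of the prime geodesics of $M$ of length at most $j\sigma$. Take $n>j$, and call the cover $M_{j+1}$.

The groups $\pi_1(M_j)$ have trivial intersection, and the number of cusps never changes. A prime geodesic of $M$ of length at most $j\sigma$ gains no new elevations after stage $j$. A closed geodesic of $M_{j+1}$ either covers a prime geodesic of $M$ longer than $j\sigma$, or covers one with degree greater than $j$. In both cases its length exceeds $j\sigma$.
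\end{proof}

\end{document}
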